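\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Counting and constructing progressions of $k$-full numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all sufficiently large $k$ and every $m\ge 3$, we prove an asymptotic formula, with best possible error term, for the number of $m$-term arithmetic progressions of $k$-full numbers up to $X$. No form of the $abc$-conjecture is used. The main step shows that a ternary linear equation has $O(X^{0.998/k})$ coprime $k$-full solutions, uniformly in its coefficients. We also construct, for every $n$, a Zariski dense family of polynomials of degree $n$ taking $2n+2$ consecutive squarefull values without a common factor.
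\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $k\ge 2$. A positive integer is {\it $k$-full} if no prime occurs in its factorization with a positive exponent smaller than $k$. For $k=2$ one says {\it squarefull} or {\it powerful}. By a theorem of Erd\H{o}s and Szekeres \cite{ErSz}, the number of $k$-full integers up to $X$ is
\begin{equation}\label{ES}
c_kX^{1/k}+O(X^{1/(k+1)}),\qquad c_k=\prod_p\Bigl(1+\sum_{j=k+1}^{2k-1}p^{-j/k}\Bigr).
\end{equation}

Any progression of positive integers becomes a progression
\begin{equation}\label{AP}
N,\ N+d,\ \ldots,\ N+(m-1)d
\end{equation}
of $k$-full numbers after multiplication by a suitable constant. Erd\H{o}s \cite{Er} asked what remains when $\gcd(N,d)=1$. Bajpai, Bennett and Chan \cite{BBC} found infinitely many coprime examples for $(m,k)=(3,2)$, $(3,3)$ and $(4,2)$. For every other pair with $m\ge3$, they deduced from the $abc$-conjecture that there are only finitely many, and that $\gcd(N,d)$ must be large.

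Without an $abc$ inequality, it has not been known for any $k$ that coprime progressions are even rarer than the dilates of $1,2,\ldots,m$. The number of these dilates up to $X$ has order $X^{1/k}$, while the trivial bound for all progressions is $O(X^{2/k})$. The exponent therefore has to be halved.

Earlier work concerns the analogous equation $a+b=c$. For $k=2$, Browning and Van Valckenborgh \cite{BVV} obtained the exponent $3/5$, which Heath-Brown \cite{HB} reduced to $3/5-3/1555+\epsilon$. For large $k$, Browning and Verzobio \cite{BV} obtained the exponent
$$
2/k-1/k^2+O(k^{-5/2})
$$
for coprime solutions. The bounds of Bernert, Browning, Lichtman and Ter\"av\"ainen \cite{BBLT} for triples with $\Rad(abc)<c^\lambda$ are nontrivial when $\lambda>9/11$, whereas here $\lambda=3/k$.

We will show that, for large $k$, the progressions obey the exact analogue of (\ref{ES}). Let $T_{m,k}(X)$ be the number of pairs of positive integers $N,d$ for which all terms of (\ref{AP}) are $k$-full and at most $X$.

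\begin{theorem}\label{thm1}
There is an effectively computable $k_0$ such that, for $k\ge k_0$ and $m\ge3$,
$$
T_{m,k}(X)=C_{m,k}X^{1/k}+O_{m,k}(X^{1/(k+1)}).
$$
Here $C_{m,k}>0$ is given by the convergent series (\ref{const}). The error term is best possible.
\end{theorem}

This rests upon the following estimate.

\begin{theorem}\label{thm2}
Let $k\ge k_0$ and let $\gamma_1,\gamma_2,\gamma_3$ be nonzero integers. The number of triples of $k$-full numbers $n_1,n_2,n_3\le X$ with
\begin{equation}\label{tern}
\gamma_1n_1+\gamma_2n_2+\gamma_3n_3=0,\qquad \gcd(\gamma_1n_1,\gamma_2n_2,\gamma_3n_3)=1,
\end{equation}
is $O(X^{0.998/k})$. The implied constant depends only upon $k$.
\end{theorem}

In a coprime progression of $k$-full numbers with $m\ge3$, the first term is odd, since otherwise $4$ would divide both $N$ and $N+2d$. Taking the coefficients to be $(1,-2,1)$ or $(1,1,-1)$, we thus obtain the following.

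\begin{corollary}
Let $k\ge k_0$ and $m\ge3$. Only $O(X^{0.998/k})$ of the progressions counted by $T_{m,k}(X)$ are coprime. Moreover, the sums of two coprime $k$-full numbers have relative density zero among the $k$-full numbers.
\end{corollary}

Our last result goes in the opposite direction. It extends the four-term progressions of \cite{BBC}, which correspond to $n=1$, to progressions of every order.

\begin{theorem}\label{thm3}
Let $n\ge1$. Consider the polynomials $f\in\mathbb{Q}[x]$ of degree $n$ for which
$$
f(0),\ f(1),\ \ldots,\ f(2n+1)
$$
are squarefull numbers with greatest common divisor $1$. Their coefficient vectors are Zariski dense in $\mathbb{P}^n$.
\end{theorem}

Density shows that these polynomials are not confined to trivial families such as squares of polynomials. They are Campana points on $\mathbb{P}^n$, relative to $2n+2$ hyperplanes with coefficient $1/2$. This pair is Calabi--Yau, and Vojta's conjecture predicts that density fails for $2n+3$ values. For comparison, Wei \cite{Wei} has proved weak approximation for $n+3$ hyperplanes in general position. Square values of quadratics were studied by Bremner \cite{Br}.

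We should state the limits of these results. We do not prove Erd\H{o}s' finiteness conjecture, and our value $k_0=10^{400000}$ is enormous. In addition, a very recent preprint \cite[Section 3.1]{Ten} quotes an effective inequality $c\ll\Rad(abc)^2$, together with a general height inequality. We have not examined the proofs of these and make no use of them. Granting the first, coprime progressions are finite in number for $k\ge7$, and Theorem \ref{thm1} has a shorter proof. An $abc$ inequality gives no information about (\ref{tern}) when the coefficients are large and squarefree, however, and it does not yield the existence statement of Theorem \ref{thm3}.

The paper is organized as follows. Section \ref{S2} contains two counting estimates. In Section \ref{S3}, we derive a gap principle from polynomial identities of Mahler. Theorems \ref{thm2}, \ref{thm1} and \ref{thm3} are proved in Sections \ref{S4}, \ref{S5} and \ref{S6}, respectively. Section \ref{S7} treats sharpness, and Section \ref{S8} describes what limits the method.

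Throughout, $\epsilon>0$ is arbitrarily small and may change from line to line. Implied constants may depend upon $k$, $m$ and $\epsilon$. We write $a\sim A$ for $A\le a<2A$, and we set
$$
\eta=10^{-4}.
$$

\section{Upper bounds for congruences and equations}\label{S2}

Our first lemma saves a square root in a multiplicative congruence. It is a standard use of moments of character sums. What matters is that the modulus need only be large compared with the variables, whatever their exponents.

\begin{lemma}\label{char}
Let $s\le2k$, and let $j_1,\ldots,j_s$ be nonzero integers with $|j_l|\le2k$. Let $A_1,\ldots,A_s\ge1$, and let $M\ge2$ be an integer with $M\ge(A_1\cdots A_s)^2$. For any unit $c$ modulo $M$, the congruence
$$
a_1^{j_1}\cdots a_s^{j_s}\equiv c\pmod M
$$
has $O(M^\epsilon(A_1\cdots A_s)^{1/2})$ solutions in integers $a_l\sim A_l$ coprime to $M$.
\end{lemma}

\begin{proof}
Put $S_l(\chi)=\sum_{a\sim A_l}\chi(a)$, and let $\mathbb{E}$ denote the average over characters modulo $M$. The number of solutions is at most
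$$
\mathbb{E}\prod_l|S_l(\chi^{j_l})|.
$$
Let $h_l$ be the largest integer with $h_l\le s$ and $A_l^{h_l}\le M$. Then $h_l\ge1$ and
$$
\sum_l\frac1{2h_l}\le\sum_l\Bigl(\frac1{2s}+\frac{\log A_l}{\log M}\Bigr)\le1.
$$
The moment $\mathbb{E}|S_l(\chi)|^{2h_l}$ counts congruences between two products of $h_l$ integers $a\sim A_l$. These products are less than $2^sM$, so one of them leaves at most $2^s$ values for the other. By the divisor bound, the moment is $O(M^\epsilon A_l^{h_l})$.

The fibres of $\chi\mapsto\chi^{j_l}$ have at most $2|j_l|^{\omega(M)}\ll M^\epsilon$ elements. The same bound therefore holds for $\mathbb{E}|S_l(\chi^{j_l})|^{2h_l}$, and H\"older's inequality completes the proof.
\end{proof}

We also need the following special case of \cite[Theorem 1.2]{BV}.

\begin{lemma}[Browning and Verzobio]\label{fermat}
Let $k\le j_1,j_2,j_3<2k$ and $B\ge2$. Uniformly in nonzero integers $b_1,b_2,b_3$, the equation
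$$
b_1x^{j_1}+b_2y^{j_2}+b_3z^{j_3}=0
$$
has $O(B^{3/\sqrt k+\epsilon})$ integer solutions with $\gcd(x,y,z)=1$ and $|x|,|y|,|z|\le B$.
\end{lemma}

\section{Identities for binomial functions}\label{S3}

Lemma \ref{char} alone cannot take us below $X^{1/k}$, since its bound must allow for the solutions $n_1=n_2$ of a congruence $n_1\equiv n_2$. To go further, we use Hermite--Pad\'e approximation. The next lemma is essentially due to Mahler \cite{Ma}; see also Bennett \cite{Be}. We include the short proof.

\begin{lemma}\label{pade}
Let $g,\nu,w$ be positive integers with $\nu<g$. There exist $F_{h,i}\in\mathbb{Z}[z]$, for $0\le h,i<w$, of degree at most $\nu$, such that each
$$
R_h(z)=\sum_{i=0}^{w-1}F_{h,i}(z)z^{gi}
$$
is divisible by $(z-1)^{w\nu}$, and $\det(F_{h,i})$ is a nonzero constant times $(z-1)^{w\nu}$.
\end{lemma}

\begin{proof}
Fix $h$. The integers $a+gi$ with $0\le a<\nu$ and $0\le i<w$, together with $\nu+gh$, are $w\nu+1$ distinct exponents. Some nonzero integer polynomial $R_h$ supported on them vanishes to order at least $w\nu$ at $z=1$.

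By Vandermonde's determinant, a nonzero polynomial with at most $w\nu$ monomials cannot vanish to this order at $1$. Hence $z^{\nu+gh}$ occurs in $R_h$. It follows that $\deg F_{h,h}=\nu$ and $\deg F_{h,i}<\nu$ for $i\ne h$, so the determinant has degree exactly $w\nu$. Column operations replace its first column by $(R_h)_h$, so it is divisible by $(z-1)^{w\nu}$.
\end{proof}

For a positive rational $u$, let $H(u)$ be the larger of its numerator and denominator in lowest terms.

\begin{lemma}\label{gap}
Let $1\le\nu<g\le k$ and $q\ge1$ be integers. Let $u,v$ be positive rationals, not both $1$, with numerators and denominators coprime to $q$. If
$$
u\equiv1\pmod q\quad\text{and}\quad u^gv\equiv1\pmod{q^k},
$$
then $q^k\ll H(u)^\nu H(v)^{k/\nu}$.
\end{lemma}

\begin{proof}
If $u=1$, then $v\ne1$ and $q^k\le H(v)$. Otherwise, apply Lemma \ref{pade} with $w=\lceil k/\nu\rceil$. The matrix $(F_{h,i}(u))$ is invertible, so
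$$
\Lambda=\sum_{i=0}^{w-1}F_{h,i}(u)v^{-i}
$$
is nonzero for some $h$. Since $w\nu\ge k$, we have $\Lambda\equiv R_h(u)\equiv0\pmod{q^k}$. Clearing denominators gives a nonzero multiple of $q^k$ of size $O(H(u)^\nu H(v)^{w-1})$.
\end{proof}

A direct application of this lemma allows one solution for each class of $u$ modulo $q$, which is slightly too many. We gain a little more by using the invariance of $u^gv$ under $(u,v)\mapsto(ut,vt^{-g})$.

\begin{lemma}\label{count}
Let $P\ge2$ and $\eta\le\rho\le1/2$. Let $q$ and $g$ be integers with
$$
P^\rho\le q\le2^kP^\rho\quad\text{and}\quad 100/\rho\le g\le k.
$$
For $1\le l\le s\le2k$, let $j_l=gb_l+e_l$, where $b_l,e_l$ are integers, $0<|j_l|\le2k$ and $|e_l|\le2k$. Suppose that $\alpha_l\ge0$ satisfy
\begin{equation}\label{hyp}
\sum_l|j_l|\alpha_l\le2k\quad\text{and}\quad\sum_l|e_l|\alpha_l\le\frac{\rho^2g}{10}.
\end{equation}
Then the products $\prod_la_l^{j_l}$, with $a_l\sim P^{\alpha_l}$ coprime to $q$, take $O(P^{\rho-\rho^2/90+\epsilon})$ distinct values in any one residue class modulo $q^k$.
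\end{lemma}

\begin{proof}
We may suppose that $P$ is large in terms of $k$. Let $\mathcal X$ be the set of values in the given class. Fix one representation of each $x\in\mathcal X$, and write
$$
x=u_x^gv_x,\qquad u_x=\prod_la_l^{b_l},\qquad v_x=\prod_la_l^{e_l}.
$$
Let $\mathcal T$ be the set of primes up to $P^{\rho^2/90}$ that do not divide $q$. Then $|\mathcal T|\gg P^{\rho^2/90}/\log P$, so it suffices to prove that $|\mathcal X|\,|\mathcal T|\le q$.

Suppose not. Then $u_xt\equiv u_yt'\pmod q$ for two distinct pairs $(x,t)$ and $(y,t')$ in $\mathcal X\times\mathcal T$. Since $t,t'<q$, we have $x\ne y$. Put
$$
u=\frac{u_xt}{u_yt'}\quad\text{and}\quad v=\frac{v_x}{v_y}\Bigl(\frac{t'}t\Bigr)^g.
$$
Then $u^gv=x/y\ne1$, and Lemma \ref{gap} applies.

Write $\mu=\rho^2/10+\rho^2/90=\rho^2/9$, so that $\mu\le1/36$. From (\ref{hyp}), we have $\sum_l|b_l|\alpha_l\le2k/g+\rho^2/10$. Hence
$$
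H(u)\ll P^{2k/g+\mu}\le P^{(2+\mu)k/g}\quad\text{and}\quad H(v)\ll P^{\mu g}.
$$
Choose $\nu=\lceil\rho g/4\rceil$. As $\rho g\ge100$, we have $\nu\le0.26\rho g<g$. Lemma \ref{gap} now gives $P^{k\rho}\ll P^{k\rho\theta}$, where
$$
\theta=0.26\,(2+1/36)+4/9<0.98.
$$
This is impossible for large $P$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{S4}

Put $P=X^{1/k}$, which we may assume to be large. As in \cite{BBLT}, we factor each term according to exponents and work in dyadic ranges. Write
$$
n_i=\prod_{j=k}^{2k-1}a_{i,j}^{\,j},\qquad a_{i,j}\sim P^{\alpha_{i,j}},
$$
where each $P^{\alpha_{i,j}}\ge1$ is a power of $2$. There are $O(P^\epsilon)$ choices of ranges. We fix one and let $Z$ be the number of solutions in it. It suffices to show that $Z\ll P^{0.9977+\epsilon}$. We have
\begin{equation}\label{size}
\sum_jj\alpha_{i,j}\le k,\qquad \sigma_i:=\sum_j\alpha_{i,j}\le1.
\end{equation}

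Call the index $i$ {\it heavy} if $\sigma_i\ge0.995$. Call it {\it fine} if those $\alpha_{i,j}$ which are less than $\eta$ have sum at least $\eta$. Say that $i$ {\it admits} $\rho$ if some subfamily of the $\alpha_{i,j}$ has sum $\rho$. By adding small terms one at a time, we see that a fine index admits some $\rho\in[\eta,2\eta]$.

Suppose that the index $3$, say, admits $\rho$, and let $q$ be the product of the corresponding $a_{3,j}$. Then $P^\rho\le q\le2^kP^\rho$ and $q^k\mid n_3$. The three terms of (\ref{tern}) are pairwise coprime, so $\gamma_1\gamma_2n_1n_2$ is coprime to $q$ and
\begin{equation}\label{cong}
\frac{n_1}{n_2}=\prod_ja_{1,j}^{\,j}a_{2,j}^{-j}\equiv-\frac{\gamma_2}{\gamma_1}\pmod{q^k}.
\end{equation}
A congruence of this type is also the starting point of \cite{HB}. There are $O(P^\rho)$ possibilities for $q$, and the value of $n_1/n_2$ determines the solution.

We claim that one of the following holds.
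\begin{enumerate}
\item[(a)] Some index is fine and a different index is not heavy.
\item[(b)] We have $\sigma_i-\max_j\alpha_{i,j}<0.33$ for each $i$.
\item[(c)] All three indices are heavy and (b) fails.
\item[(d)] One index admits some $\rho\in[\eta,1/2]$ and the other two are not fine.
\end{enumerate}
Indeed, suppose that (a), (b) and (c) fail. Then some index is not heavy, and so the other two are not fine. If the first index is fine, we have (d). Otherwise no index is fine. Since (b) fails, some index then has two entries $\alpha_{i,j}\ge\eta$. The smaller of these is at most $1/2$, and again we have (d).

\subsection{The case (a)}
Suppose that $3$ is fine and $1$ is not heavy. Form $q$ with $\rho\in[\eta,2\eta]$. Since $q^k\ge P^{\eta k}\ge P^4$, we may apply Lemma \ref{char} to (\ref{cong}). Summing over $q$,
$$
Z\ll P^{2\eta+(\sigma_1+\sigma_2)/2+\epsilon}\le P^{0.9977+\epsilon}.
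$$

\subsection{The case (b)}
In each $n_i$, fix every variable except one with $\alpha_{i,j}$ maximal. There are $O(P^{0.99})$ ways to do so. Lemma \ref{fermat} yields
$$
Z\ll P^{0.99+3/\sqrt k+\epsilon},
$$
which suffices.

\subsection{The case (c)}
We may suppose that $\alpha_{3,j}\le\sigma_3-0.33$ for all $j$. Some subfamily of these numbers has sum in $[0.33,\sigma_3-0.33]$. To see this, take a single entry if one is at least $0.33$, and otherwise add entries until the sum lies in $[0.33,0.66)$. Passing to the complementary subfamily if necessary, we find that $3$ admits some $\rho\in[0.33,1/2]$.

Apply Lemma \ref{count} to (\ref{cong}) with $g=k$, writing each exponent $\pm j$ as $\pm k\pm(j-k)$. The first condition in (\ref{hyp}) follows from (\ref{size}). So does the second, since
$$
\sum_{i=1}^2\sum_j(j-k)\alpha_{i,j}\le k(2-\sigma_1-\sigma_2)\le\frac k{100}\le\frac{\rho^2k}{10}.
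$$
Summing over $q$, we obtain
$$
Z\ll P^{2\rho-\rho^2/90+\epsilon}\le P^{1-1/360+\epsilon}\le P^{0.9973+\epsilon}.
$$

\subsection{The case (d)}
Suppose that $3$ admits $\rho\in[\eta,1/2]$ and that $1$ and $2$ are not fine. Fix the variables of $n_1$ and $n_2$ with $\alpha_{i,j}<\eta$, in one of $O(P^{2\eta})$ ways. At most $2/\eta=20000$ variables remain in (\ref{cong}). Denote their signed exponents by $j_l$ and their sizes by $P^{\alpha_l}$, so that $\sum_l\alpha_l\le2$.

We now find an approximate common divisor of the $j_l$, a device used by Bombieri \cite{Bo}. Let $B=40/\eta^2$, and note that $k\ge k_0\ge4B^{40001}$. By Dirichlet's theorem, there is a positive integer $Q\le B^{20000}$ such that each $Qj_l/k$ lies within $1/B$ of an integer $b_l$. Put $g=\lfloor k/Q\rfloor$. Then $k\ge g\ge k/(2Q)\ge100/\eta$, and
$$
\Bigl|\frac{j_l}g-\frac{Qj_l}k\Bigr|\le\frac{2Q}g\le\frac{4Q^2}k\le\frac1B.
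$$
Thus $e_l=j_l-gb_l$ satisfies $|e_l|\le2g/B=\eta^2g/20$, and (\ref{hyp}) holds. Lemma \ref{count} gives
$$
Z\ll P^{2\eta+2\rho-\rho^2/90+\epsilon}\le P^{0.9975+\epsilon}.
$$
This completes the proof of Theorem \ref{thm2}.

\section{Proof of Theorem \ref{thm1}}\label{S5}

Write $(N,d)=t(N_0,d_0)$ with $\gcd(N_0,d_0)=1$. Put $L=N_0+(m-1)d_0$, and let $r$ be the product of the primes $p$ such that
$$
1\le\nu_p(N_0+jd_0)<k\quad\text{for some }0\le j<m.
$$
No prime divides both $N_0$ and $N_0+d_0$. Examining one prime at a time, we see that (\ref{AP}) consists of $k$-full numbers precisely when $t$ is a $k$-full multiple of $r$. The smallest such progression has last term $Lr^k$.

\begin{proposition}\label{prim}
If $k\ge k_0$, the number of coprime pairs $(N_0,d_0)$ with $Lr^k\le W$ is $O(W^{0.9996/k})$.
\end{proposition}

\begin{proof}
At the cost of a factor $W^\epsilon$, we may assume that $L\sim Y^k$ and $r\sim R$, where $R,Y\ge1$ and $RY\le W^{1/k}$. Divide the identity
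$$
N_0+(N_0+2d_0)=2(N_0+d_0)
$$
by $\gcd(N_0,2)$. This gives pairwise coprime integers $b_i\le2L$ with $b_1+b_2=b_3$, any two of which determine $(N_0,d_0)$. Write $b_i=\gamma_in_i$, where every prime factor of $\gamma_i$ divides $2r$, and $n_i$ is coprime to $2r$. Each $n_i$ is $k$-full.

We use the standard fact that $O((xz)^\epsilon)$ integers up to $x$ are composed of primes dividing a given integer $z$. Choosing $r$, then the $\gamma_i$, and applying Theorem \ref{thm2}, we find that the number of pairs is
$$
\ll RY^{0.998}W^\epsilon.
$$
On the other hand, $\Rad(\gamma_i\gamma_j)\le(2r)^{2/3}$ for some $i\ne j$. Choosing this radical, then $\gamma_i,\gamma_j$, and then $n_i,n_j$, we find that the number of pairs is also
$$
\ll R^{2/3}Y^2W^\epsilon.
$$
The geometric mean of these two bounds, with weights $0.9985$ and $0.0015$, is at most $(RY)^{0.99951}W^\epsilon$.
\end{proof}

Since $0.9996/k<1/(k+1)$ and $k^{\omega(r)}\ll r^\epsilon$, it follows that
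\begin{equation}\label{conv}
\sum_{N_0,d_0}k^{\omega(r)}(Lr^k)^{-1/(k+1)}<\infty.
\end{equation}
Here and below, the sum is over all pairs of coprime positive integers.

Every $k$-full multiple of $r$ has a unique representation $t=r^kawy^k$ in positive integers, where $a\mid r^{k-1}$, and $w$ is coprime to $r$ with all its prime exponents in $[k+1,2k-1]$. Therefore
\begin{equation}\label{exact}
T_{m,k}(X)=\sum_{N_0,d_0}\ \sum_a\ \sum_w\Bigl\lfloor\Bigl(\frac X{Lr^kaw}\Bigr)^{1/k}\Bigr\rfloor.
\end{equation}
The integers $w$ are $(k+1)$-full. By (\ref{ES}) and partial summation, for every $U>0$,
$$
\sum_w\min\{1,(U/w)^{1/k}\}\ll U^{1/(k+1)}.
$$
There are $k^{\omega(r)}$ choices for $a$. By (\ref{conv}), removing the integer parts in (\ref{exact}) thus changes the sum by $O(X^{1/(k+1)})$. Evaluating the sums over $a$ and $w$ as Euler products, we are left with $C_{m,k}X^{1/k}$, where
\begin{equation}\label{const}
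C_{m,k}=c_k\sum_{N_0,d_0}L^{-1/k}\prod_{p\mid r}\frac1{p+1-p^{1-1/k}}.
\end{equation}
In particular, this series converges. This proves the asymptotic formula. The optimality of the error term is shown in Section \ref{S7}.

\section{Proof of Theorem \ref{thm3}}\label{S6}

The construction of \cite{BBC} takes multiples of a point on an elliptic curve. We use instead the Jacobian $J$ of the smooth projective curve
$$
C:\ y^2=\Pi(x),\qquad \Pi(x)=x(x-1)\cdots(x-2n-1),
$$
which has genus $n$. The geometric link between such curves and arrangements of $2n+2$ hyperplanes is known; see, for example, \cite{GSSZ}. Let $W_i=(i,0)$ for $0\le i\le2n+1$, and let $\iota$ be the hyperelliptic involution.

\subsection{The choice of a point}
Let $M$ be a large multiple of $(2n+1)!$, and let $A\in C(\overline{\mathbb{Q}})$ have $x$-coordinate $-1/M$. Put $G=[A-W_0]\in J$.

We claim that no nonzero endomorphism of $J$ kills $G$, once $M$ is large enough. The argument is that of Demjanenko and Manin \cite[\S5.2]{Se}. Let $\hat h$ be the canonical height attached to a symmetric ample line bundle $\mathcal L$ on $J$. Let $h$ be a height on $C$ attached to a divisor of degree one, and embed $C$ in $J$ using $W_0$. For each $\phi\in\operatorname{End}(J)$,
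$$
\hat h(\phi(G))/h(A)\longrightarrow\deg(\phi^*\mathcal L|_C)\qquad\text{as }M\to\infty.
$$
Both sides are quadratic forms on a lattice of finite rank. The right-hand side is positive definite, because $C$ generates $J$. The left-hand side is therefore positive definite for large $M$, which proves the claim. Fix such an $M$.

By Poincar\'e reducibility, every proper algebraic subgroup of $J$ is killed by a nonzero endomorphism. Hence the points $tG$ are Zariski dense in $J$ as $t$ runs through any infinite arithmetic progression.

From now on, we use the model $\Pi(-1/M)y^2=\Pi(x)$ of $C$ over $\mathbb{Q}$. On it, the points $A$, $\iota A$ and $W_i$ are rational.

\subsection{The polynomials}
For $t\equiv n\pmod2$, the divisor
$$
E_t=\frac{n+t}2A+\frac{n-t}2\,\iota A
$$
has degree $n$. Since $A+\iota A$ is linearly equivalent to $2W_i$, we have
\begin{equation}\label{class}
[E_t-nW_i]=t[A-W_i]\qquad\text{for every }i.
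\end{equation}
By Riemann--Roch, there is an effective divisor $D_t=E_t+\operatorname{div}(\psi_t)$ with $\psi_t\in\mathbb{Q}(C)^*$. Let $f_t\in\mathbb{Q}[x]$ be a polynomial whose roots, with multiplicity, are the finite $x$-coordinates of the points of $D_t$.

The Abel--Jacobi map $\Sym^nC\to J$ is birational, and the map $\Sym^nC\to\Sym^n\mathbb{P}^1=\mathbb{P}^n$ is surjective. By (\ref{class}) with $i=0$, the $f_t$ are therefore Zariski dense in $\mathbb{P}^n$ as $t$ runs through any infinite progression of the right parity. We may discard those $f_t$ which have degree less than $n$ or share a root with $\Pi$.

The function $g_i=(x-i)/x$ has divisor $2W_i-2W_0$. By Weil reciprocity,
$$
\frac{f_t(i)}{f_t(0)}=g_i(D_t)=g_i(E_t)\Bigl(\frac{\psi_t(W_i)}{\psi_t(W_0)}\Bigr)^2.
$$
As $g_i(A)=g_i(\iota A)=1+iM$, this gives
\begin{equation}\label{sq}
f_t(i)/f_t(0)\in(1+iM)^n\,\mathbb{Q}^{*2}.
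\end{equation}
In particular, we may scale $f_t$ so that $f_t(0),\ldots,f_t(2n+1)$ are positive integers with greatest common divisor $1$.

\subsection{The case of even $n$}
For every prime $p$, (\ref{sq}) shows that the $\nu_p(f_t(i))$ all have the same parity. One of them is zero. Thus all the values are squares, and the theorem follows.

\subsection{The case of odd $n$}
Let $S=\prod_i(1+iM)$, an odd integer. For $p\nmid S$, the preceding argument shows that all the valuations are even.

Suppose that $p\mid1+iM$. Then $p>2n+1$, and $p\nmid1+jM$ for $j\ne i$. By (\ref{sq}), the $\nu_p(f_t(j))$ with $j\ne i$ have the same parity. It is enough to arrange that
\begin{equation}\label{goal}
\nu_p(f_t(i))\ge2,
\end{equation}
since one of the other valuations is then zero, and so all of them are even.

Over $F=\mathbb{Q}_p(\sqrt{\Pi(-1/M)})$, our curve is isomorphic to $y^2=\Pi(x)$, which has good reduction. Since $-1/M\equiv i\pmod p$, the points $A$ and $W_i$ have the same reduction. Thus $[A-W_i]$ lies in the kernel of reduction in $J(F)$, which is a pro-$p$ group. By (\ref{class}), the class $[D_t-nW_i]$ tends to $0$ as $\nu_p(t)\to\infty$.

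It follows that every limit point of the $D_t$ in the compact space $(\Sym^nC)(F)$, as $\nu_p(t)\to\infty$, lies in the linear system $|nW_i|$. The Weierstrass gaps at $W_i$ are $1,3,\ldots,2n-1$, and these include $n$. So $W_i$ is a base point of $|nW_i|$. Consequently, every limit point of
$$
(f_t(0):\cdots:f_t(2n+1))\in\mathbb{P}^{2n+1}(\mathbb{Q}_p)
$$
has vanishing coordinate of index $i$. By our normalization, (\ref{goal}) holds whenever $\nu_p(t)$ is large enough.

We may therefore let $t$ run through the odd multiples of a sufficiently high power of $S$. This completes the proof of Theorem \ref{thm3}.

\section{Sharpness of Theorems \ref{thm1} and \ref{thm3}}\label{S7}

By (\ref{exact}), the difference $C_{m,k}X^{1/k}-T_{m,k}(X)$ is a sum of fractional parts, all nonnegative. Keep only the terms with $N_0=d_0=a=1$, and put $U=X/(Lr^k)$. Each $w=z^{k+1}$ in $(U,2^kU]$, with $z$ squarefree and coprime to $r$, contributes at least $1/2$. Hence, for large $X$,
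$$
C_{m,k}X^{1/k}-T_{m,k}(X)\asymp X^{1/(k+1)}.
$$
This is the last assertion of Theorem \ref{thm1}.

For Theorem \ref{thm3}, sharpness is conditional. The conditions $f(i)=0$, for $0\le i\le2n+2$, define $2n+3$ hyperplanes in general position in $\mathbb{P}^n$. Suppose that the values $f(i)$ are positive integers without a common factor, and let $V$ be the largest of them. Vojta's conjecture with truncated counting functions \cite{Vo} gives
$$
\prod_i\Rad(f(i))\gg_{n,\epsilon}V^{n+2-\epsilon}
$$
outside a proper closed subset. If all the values are squarefull, the left-hand side is at most $V^{n+3/2}$. Under this conjecture, such polynomials cannot be Zariski dense.

\section{Concluding remarks : small values of $k$}\label{S8}

We have made no attempt to optimize the constants $0.998$ and $k_0$. The size of $k_0$ comes from Dirichlet's theorem in case (d). A substantially smaller exponent appears to need a new idea. The difficult solutions are those whose prime exponents are spread over the whole interval $[k,2k)$, where we have only the square-root saving of Lemma \ref{char}.

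It is natural to expect Theorem \ref{thm1} to hold, at least in the form $T_{m,k}(X)\sim C_{m,k}X^{1/k}$, for all $m\ge3$ and $k\ge2$ other than $(m,k)=(3,2)$. By the argument of Section \ref{S5}, it would suffice to prove Proposition \ref{prim} with any exponent below $1/k$.

\begin{thebibliography}{99}

\bibitem{BBC} P. Bajpai, M. A. Bennett and T. H. Chan, \emph{Arithmetic progressions in squarefull numbers}, arXiv:2302.03113.

\bibitem{Be} M. A. Bennett, \emph{Rational approximation to algebraic numbers of small height: the Diophantine equation $|ax^n-by^n|=1$}, J. Reine Angew. Math. \textbf{535} (2001), 1--49.

\bibitem{BBLT} C. Bernert, T. Browning, J. D. Lichtman and J. Ter\"av\"ainen, \emph{Bounds on the exceptional set in the $abc$ conjecture}, arXiv:2410.12234.

\bibitem{Bo} E. Bombieri, \emph{Effective Diophantine approximation on $\mathbb{G}_m$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{20} (1993), 61--89.

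\bibitem{Br} A. Bremner, \emph{On square values of quadratics}, Acta Arith. \textbf{108} (2003), 95--111.

\bibitem{BVV} T. D. Browning and K. Van Valckenborgh, \emph{Sums of three squareful numbers}, Exp. Math. \textbf{21} (2012), 204--211.

\bibitem{BV} T. Browning and M. Verzobio, \emph{Sums of three powerful numbers}, arXiv:2608.24512.

\bibitem{Er} P. Erd\H{o}s, \emph{Problems and results on number theoretic properties of consecutive integers and related questions}, Proc. Fifth Manitoba Conf. on Numerical Mathematics (1976), 25--44.

\bibitem{ErSz} P. Erd\H{o}s and G. Szekeres, \emph{\"Uber die Anzahl der Abelschen Gruppen gegebener Ordnung und \"uber ein verwandtes zahlentheoretisches Problem}, Acta Sci. Math. (Szeged) \textbf{7} (1934), 95--102.

\bibitem{GSSZ} R. Gerkmann, M. Sheng, D. van Straten and K. Zuo, \emph{On the monodromy of the moduli space of Calabi--Yau threefolds coming from eight planes in $\mathbb{P}^3$}, Math. Ann. \textbf{355} (2013), 187--214.

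\bibitem{HB} D. R. Heath-Brown, \emph{Counting square-full solutions to $x+y=z$}, arXiv:2601.07817.

\bibitem{Ma} K. Mahler, \emph{Ein Beweis des Thue--Siegelschen Satzes \"uber die Approximation algebraischer Zahlen f\"ur binomische Gleichungen}, Math. Ann. \textbf{105} (1931), 267--276.

\bibitem{Se} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.

\bibitem{Ten} \emph{Ten existential witnesses for the integers in the rationals}, arXiv:2612.50279.

\bibitem{Vo} P. Vojta, \emph{A more general $abc$ conjecture}, Internat. Math. Res. Notices (1998), no. 21, 1103--1116.

\bibitem{Wei} D. Wei, \emph{Weak approximation for Campana points on projective spaces}, arXiv:2610.05032.

\end{thebibliography}
\end{document}
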